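\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\tE}{\widetilde E}
\newcommand{\hE}{\widehat E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

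\title[The YTD conjecture for generic K\"ahler classes]{The Yau--Tian--Donaldson conjecture for generic K\"ahler classes on non-ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the original, non-uniform Yau--Tian--Donaldson conjecture for almost every K\"ahler class on a non-ruled K\"ahler surface, provided that the surface is obtained from its minimal model by blowing up distinct points, or that its Picard number is not maximal. In these classes K-semistability already implies the existence of a constant scalar curvature K\"ahler (cscK) metric. The proof rests on monotonicity formulas for the Donaldson--Futaki invariant as the K\"ahler class varies. They also show that the cscK classes of a minimal non-ruled surface form a contractible cone, and that every K\"ahler class on a point blow-up of a very general complex torus, of any dimension, contains a cscK metric.
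\end{abstract}

\maketitle

\section{Introduction}

\noindent The Yau--Tian--Donaldson (YTD) conjecture predicts that a K\"ahler class $\alpha$ on a compact K\"ahler manifold $X$ contains a cscK metric exactly when $(X,\alpha)$ is K-polystable. K-stability for arbitrary K\"ahler classes was introduced by Sj\"ostr\"om Dyrefelt \cite{SD18} and Dervan--Ross \cite{DR17}, who proved that cscK classes are K-semistable.

For the converse one must now distinguish two statements. The \emph{uniform} version is a theorem: Trusiani \cite{Tru26a,Tru26b} proved that uniform K-stability is equivalent to the existence of a unique cscK metric, building on \cite{CC21,Li22,MW25}. Other correspondences with strengthened stability conditions are given in \cite{BJ25,DZ25}. The \emph{original} version asks only that Donaldson--Futaki invariants be positive. It holds for the anticanonical class of a Fano manifold \cite{CDS15} and for toric surfaces \cite{Don09}, but Liu \cite{Liu26} has shown that it is false in general.

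It is then natural to ask whether failure is typical or exceptional. The transcendental theory gives this question a precise meaning, since $\alpha$ ranges over the whole K\"ahler cone $\cC\subset H^{1,1}(X,\RR)$. Write
\[
\cU=\{\alpha\in\cC \text{ cscK}\}\ \subset\ \cS=\{\alpha\in\cC \text{ K-semistable}\},\qquad \cN=\cS\setminus\cU .
\]
Any class that is K-polystable without being cscK lies in $\cN$. Our main result is the following.

\begin{thmx}\label{A}
Let $X$ be a compact K\"ahler surface of non-negative Kodaira dimension. Suppose that at least one of the following holds:
\begin{enumerate}
\item[(a)] $X$ is minimal, or is the blow-up of a minimal surface at distinct points;
\item[(b)] the Picard number of $X$ is smaller than $h^{1,1}(X)$.
\end{enumerate}
Then $\cN$ is a closed, nowhere dense subset of $\cC$ of Lebesgue measure zero, and for every K\"ahler class $\alpha\notin\cN$,
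\[
\alpha \text{ is cscK}\iff (X,\alpha)\text{ is K-stable}\iff (X,\alpha)\text{ is K-semistable}.
\]
If $X$ is projective and satisfies {\rm(a)}, then $\cN\cap N^1(X)_\RR$ is also nowhere dense and of measure zero in $N^1(X)_\RR$.
\end{thmx}

\noindent Condition (a) is reached from any non-ruled surface by an arbitrarily small deformation, which moves the centres of the blow-ups apart. Condition (b) holds for every non-projective surface. The last assertion gives the algebraic YTD conjecture for an open dense set of polarisations.

\begin{rem}
We make no claim about the K-stability of the classes in $\cN$. We also do not treat ruled surfaces, or surfaces of maximal Picard number that involve infinitely near points.
\end{rem}

\subsection{Monotonicity in the canonical direction}
Along the K\"ahler--Ricci flow the class $\alpha$ evolves as $\alpha+tK$, where $K=c_1(K_X)$. On a minimal surface this strictly improves stability.

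\begin{thmx}\label{B}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with $K$ nef. Suppose that $n=2$, or that $K^2=0$ in $H^4(X,\RR)$. If $(X,\alpha)$ is K-semistable, then $\alpha+tK$ contains a cscK metric for every $t>0$.
\end{thmx}

\begin{cor}\label{cone}
In this situation $\cU$ is contractible, $\cS$ is its closure in $\cC$, and $\cN$ has measure zero. If $K\ne0$, every line parallel to $K$ contains at most one point of $\cN$.
\end{cor}

\noindent It was known that $\alpha+tK$ is cscK for \emph{large} $t$ whenever $K$ is nef, see \cite{SD22}. Example \ref{three} shows that Theorem \ref{B} fails for threefolds with ample canonical class.

\subsection{Monotonicity in transcendental directions}
Call $\gamma\in H^{1,1}(X,\RR)$ \emph{null} if it pulls back to zero on a resolution of each irreducible analytic subset $Z\subsetneq X$. On a surface this means that $\gamma$ is orthogonal to all curves.

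\begin{thmx}\label{C}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ such that $K$ is the class of a non-zero effective $\mathbb Q$-divisor. Let $\alpha,\alpha'$ be K\"ahler classes with $\alpha-\alpha'$ null and $\alpha'^n<\alpha^n$. If $(X,\alpha)$ is K-semistable, then $\alpha'$ contains a cscK metric.
\end{thmx}

\noindent A variant of the proof removes the smallness assumption from the blow-up theorem of Arezzo--Pacard \cite{AP06} when the base has few subvarieties.

\begin{thmx}\label{D}
Let $M$ be a compact K\"ahler manifold of dimension $n\ge2$ with $c_1(M)=0$. Let $x_1,\dots,x_k$ be distinct points, none of which lies on an irreducible analytic subset of dimension strictly between $0$ and $n$. Then every K\"ahler class on the blow-up of $M$ at $x_1,\dots,x_k$ contains a cscK metric.
\end{thmx}

\noindent This applies to arbitrary points of a very general torus, and to very general points of a very general hyperk\"ahler manifold. Entov and Verbitsky \cite{EV16} used the same scarcity of subvarieties to show that the exceptional divisors can be as large as the volume of $M$ allows. These blow-ups are therefore Calabi dream manifolds in the terminology of Chen--Cheng.

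Several ideas below come from earlier work. The loci $\cU$ and $\cS$, and the transfer of test configurations between K\"ahler classes, were studied in \cite{SD19}. Moving a test configuration in the canonical direction is the basic step of Li--Xu \cite{LX14} for Fano varieties. Boucksom--Jonsson \cite{BJ23} express the Mabuchi functional through the derivative of the energy in that direction. Our contribution is a set of inequalities for the next derivative.

\subsection{Structure of the paper}
Section \ref{prelim} collects the results that we quote. Theorem \ref{B} is proved in Section \ref{nef}, and Theorems \ref{C} and \ref{D} in Section \ref{null}. Section \ref{exc} treats the variation of the class along a $(-1)$-curve and completes the proof of Theorem \ref{A}.

\section{Preliminaries}\label{prelim}

\subsection{Test configurations}
Let $X$ be a compact K\"ahler manifold of dimension $n\ge2$. For $\alpha\in\cC$ put
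\[
V=\alpha^n,\qquad s=nK\cdot\alpha^{n-1}/V ,
\]
so that $-s$ is the mean scalar curvature.

A \emph{model} is a compact K\"ahler manifold $\cX$ with a $\CC^*$-equivariant modification $\cX\to X\times\PP^1$ that is an isomorphism away from $X\times\{0\}$. Let $p:\cX\to X$ be the projection. Let $G_0,\dots,G_N$ be the components of the central fibre $\cX_0$, where $G_0$ is the strict transform of $X\times\{0\}$. Then $p(G_j)\neq X$ for $j\ge1$, and
\[
K_{\cX/\PP^1}=p^*K+R ,
\]
where $R$ is an effective divisor with support $G_1\cup\dots\cup G_N$.

A \emph{test configuration} for $\alpha$ is a model with a class $\cA=p^*\alpha+\cD$, where $\cD$ is an $\RR$-divisor supported on $\cX_0$. It is \emph{K\"ahler} if $\cA+c\cX_0$ is K\"ahler for $c\gg0$. In that case set
\[
\DF=\frac1V\Big(K_{\cX/\PP^1}\cdot\cA^n-s\frac{\cA^{n+1}}{n+1}\Big),\qquad
\J=\frac1V\Big(\cA\cdot p^*\alpha^n-\frac{\cA^{n+1}}{n+1}\Big)\ge0 .
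\]
Neither number changes when a multiple of $\cX_0$ is added to $\cA$.

\begin{mydef}
$(X,\alpha)$ is \emph{K-semistable} if $\DF\ge0$ for all K\"ahler test configurations. It is \emph{uniformly K-stable} if $\DF\ge\delta\J$ for all of them, with some fixed $\delta>0$.
\end{mydef}

\noindent K-stability lies between these two conditions. Allowing singular total spaces does not change K-semistability, and for $\alpha=c_1(L)$ one recovers the algebraic notion \cite[\S3.4--3.5]{SD18}.

Uniform K-stability can be tested on models with reduced central fibre. Indeed, semistable reduction after a base change of degree $d$ replaces $\J$ by $d\J$ and $\DF$ by a number at most $d\,\DF$, and the pulled back class can then be perturbed to a K\"ahler one \cite[\S3.6]{SD18}.

A K\"ahler test configuration stays K\"ahler when $\alpha$ is slightly perturbed, so $\cS$ is closed in $\cC$.

\subsection{Volumes}
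Let $\beta$ be a big class on a compact K\"ahler manifold of dimension $m$, with positive product $\langle\beta^{m-1}\rangle$. We use four facts.
\begin{enumerate}
\item[(V1)] The volume is $C^1$ on the big cone, with differential $m\langle\beta^{m-1}\rangle$ \cite{Tos26}.
\item[(V2)] For a prime divisor $Z$, the number $\langle\beta^{m-1}\rangle\cdot Z$ is the restricted volume of $\beta$ along $Z$ \cite{Tos26}. In particular it is non-negative, and it does not decrease when a nef class is added to $\beta$.
\item[(V3)] Suppose that on a modification $\beta$ is the sum of a nef class $P$ and an effective $\RR$-divisor. Then $P^{m-1}\cdot\theta\le\langle\beta^{m-1}\rangle\cdot\theta$ for every nef class $\theta$. There is a sequence of such decompositions for which $P^m\to\vol(\beta)$ and the push-forward of $P^{m-1}$ tends to $\langle\beta^{m-1}\rangle$ \cite{BDPP13}.
\item[(V4)] If $P,F$ are nef and $P^m>mP^{m-1}\cdot F$, then $P-F$ is big \cite{Pop16}.
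\end{enumerate}

\subsection{Big test configurations}
Call a test configuration \emph{big} if every $G_j$ has positive coefficient in $\cD$. The class $\cA$ is then big, and we set
\begin{equation}\label{Phi}
U=\frac{\vol(\cA)}{n+1},\qquad \Phi=\langle\cA^n\rangle\cdot K_{\cX/\PP^1}-sU .
\end{equation}
After adding a multiple of $\cX_0$, a K\"ahler test configuration is big and $\cA$ is a K\"ahler class. With this normalisation $\Phi=V\cdot\DF$.

\begin{thm}[{\cite[Theorems A, B and \S5]{Tru26b}}]\label{tru}
Let $\alpha$ be a K\"ahler class on $X$.
\begin{enumerate}
\item $\alpha$ contains a unique cscK metric if and only if $(X,\alpha)$ is uniformly K-stable.
\item For every big test configuration for $\alpha$, the number $\Phi/V$ is a limit of Donaldson--Futaki invariants of K\"ahler test configurations for $\alpha$. In particular $\Phi\geq0$ if $\alpha\in\cS$.
\end{enumerate}
\end{thm}

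\noindent The manifolds in Theorems \ref{A}--\ref{D} are not uniruled, so they have no non-zero holomorphic vector fields with zeros. Hence their cscK metrics are unique \cite{BB17}, the set $\cU$ is open \cite{LS94}, and $\cU$ is the set of uniformly K-stable classes. In particular $\cN$ is closed in $\cC$.

The next lemma is a form of the usual $\alpha$-invariant bound, compare \cite{BHJ17}.

\begin{lem}\label{ent}
For each $\alpha\in\cC$ there is $\delta>0$ such that $R\cdot\cA^n\ge\delta V\J$ for all K\"ahler test configurations for $\alpha$.
\end{lem}

\begin{proof}
Normalise $\cA=p^*\alpha-D$ with $D$ supported on $G_1\cup\dots\cup G_N$. Let $\Omega$ be a K\"ahler form in $\cA+c\cX_0$, and let $T$ be its push-forward to $X\times\PP^1$. The pull-back of $T$ is $\Omega+[D]$, so $D\geq0$.

The restriction of $T$ to $X\times\{0\}$ is a positive current in $\alpha$. Its Lelong numbers are bounded by a constant $\nu$ depending only on $\alpha$, and hence so are those of $T$ at points of $X\times\{0\}$. Skoda's integrability theorem gives $\ord_{G_j}D\le\nu(\ord_{G_j}R+1)$. Thus $D\le2\nu R$.

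On the other hand,
\[
(n+1)V\J=-\cA^{n+1}=\sum_{j=0}^nD\cdot\cA^j\cdot p^*\alpha^{n-j}.
\]
The terms of this sum increase with $j$, since $D^2\cdot\cA^j\cdot p^*\alpha^{n-1-j}\le0$ by Zariski's lemma. Therefore $V\J\le D\cdot\cA^n\le2\nu R\cdot\cA^n$.
\end{proof}

\section{Variation in nef directions}\label{nef}

\subsection{A monotone Wronskian}
Let $\theta$ be a nef class on $X$, and let $t$ range over an interval on which $\alpha_t=\alpha+t\theta$ is K\"ahler. Fix a model and a divisor $\cD$ with positive coefficients. The classes $\cA_t=p^*\alpha_t+\cD$ are big test configurations, and $V,s,U,\Phi$ become functions of $t$. By (V1), $U'=\langle\cA_t^n\rangle\cdot p^*\theta$.

\begin{lem}\label{wr}
If $n=2$ or $\theta^2=0$, then $W=VU'-V'U$ is non-decreasing.
\end{lem}

\begin{proof}
Fix $t$ and $h>0$. Let $P$ run through approximations of $\cA_t$ as in (V3); we omit pull-backs from the notation. Applying (V3) to the nef class $P+h\theta$ gives
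\begin{equation}\label{step}
U'(t+h)\ge(P+h\theta)^n\cdot\theta .
\end{equation}
If $\theta^2=0$, this shows that $U'$ is non-decreasing. Since $V''=0$, the lemma follows in this case.

Let $n=2$. Restricting to a general fibre over $\PP^1$ gives $P^2\cdot\cX_0\le V$. By (V4), the class $P-c\cX_0$ is big for $0<c<P^3/(3V)$. Intersecting it with $\alpha_t^2$ gives $P\cdot\alpha_t^2\ge cV$, and therefore
\[
P\cdot\alpha_t^2\ge P^3/3 .
\]
The space $H^4(X,\RR)$ is one-dimensional, so $2\theta^2=(V''/V)\,\alpha_t^2$. The right-hand side of \eqref{step} equals $P^2\cdot\theta+2hP\cdot\theta^2$. Passing to the limit in $P$, we find
\[
U'(t+h)-U'(t)\ge h\,V''(t)\,U(t)/V(t).
\]
So the continuous function $W$ has non-negative lower right derivative everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
If $K=0$, every class is cscK by Yau's theorem. Otherwise take $\theta=K$. Then $V$ is strictly increasing and $sV=V'$. Put $H(t)=\langle\cA_t^n\rangle\cdot R$, which is non-decreasing by (V2). By \eqref{Phi},
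\[
V\Phi=VH+W .
\]
Lemma \ref{wr} now gives the monotonicity formula
\begin{equation}\label{mono}
V(t)\Phi(t)\ \ge\ V(0)\Phi(0)+\big(V(t)-V(0)\big)H(t),\qquad t\ge0 .
\end{equation}

Fix $t>0$. Any K\"ahler test configuration for $\alpha+tK$ can be normalised to have the form $\cA_t$, with $\cA_t$ a K\"ahler class. Then $\cA_0$ is a big test configuration for $\alpha$, so $\Phi(0)\ge0$ by Theorem \ref{tru}. By \eqref{mono} and Lemma \ref{ent},
\[
\DF\ \ge\ \delta\Big(1-\frac{\alpha^n}{(\alpha+tK)^n}\Big)\J ,
\]
with $\delta$ independent of the test configuration. So $\alpha+tK$ is uniformly K-stable, and therefore cscK. \qed

\begin{proof}[Proof of Corollary \ref{cone}]
We may assume $K\ne0$. The assertions about lines and about the closure follow at once from Theorem \ref{B}, and $\cN$ has measure zero by Fubini's theorem.

By \cite{SD22}, each $\alpha\in\cC$ satisfies $\alpha+tK\in\cU$ for some $t>0$. By openness and Theorem \ref{B}, a single $t$ works for all $\alpha$ in a given compact subset of $\cC$. A sphere mapped to $\cU$ can thus be translated inside $\cU$ along $K$ until its convex hull lies in $\cU$. Hence the open set $\cU$ is weakly contractible, and so contractible.
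\end{proof}

\begin{ex}\label{three}
We construct a threefold with $K$ ample and a cscK class $\alpha$ such that $\alpha+tK\notin\cS$ for some $t>0$.

Let $Y$ be the blow-up of $\PP^1\times\PP^2$ at a point, with exceptional divisor $E$. Let $f,g$ be the hyperplane classes of the factors and let $h=f+g$. For a small rational $\varepsilon>0$ consider the ample classes
\[
\omega=h-\tfrac\varepsilon2E,\qquad \chi=f+\varepsilon\big(h-\tfrac15E\big).
\]
Then $c=3\chi\cdot\omega^2/\omega^3=1+3\varepsilon+O(\varepsilon^3)$. We claim that there is $\eta>0$ such that
\begin{equation}\label{Jpos}
\big(c\,\omega^d-d\,\chi\cdot\omega^{d-1}\big)\cdot Z\ \ge\ \eta\,\omega^d\cdot Z
\end{equation}
for all subvarieties $Z$ of dimension $d\in\{1,2\}$. For $Z\subset E$ this follows from $c/2>2/5$. For $Z\not\subset E$, note that $d\,f\cdot h^{d-1}\cdot Z\le h^d\cdot Z$, and that the multiplicity of the image of $Z$ at the point is at most $h^d\cdot Z$. So the left-hand side is at least $\frac\varepsilon2h^d\cdot Z$.

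Let $\pi:X\to Y$ be the double cover branched along a general member of $|2k\chi|$, with $k$ large and divisible. Then $K=k\pi^*\chi_k$, where $\chi_k=\chi+K_Y/k\to\chi$. For large $k$, the inequality \eqref{Jpos} persists on $X$ for the pair $(\pi^*\omega,\pi^*\chi_k)$, with the corresponding constant $c$ and a smaller $\eta$. By G.~Chen's criterion for the J-equation and its application to manifolds with ample canonical class \cite{Che21}, the class $\alpha=\pi^*\omega$ is cscK.

Now put $\beta=\omega+\chi$. Then $c'=3\chi\cdot\beta^2/\beta^3=\frac12+O(\varepsilon)$, and
\[
(c'\beta^2-2\chi\cdot\beta)\cdot E=\tfrac7{10}\varepsilon^2\big(\tfrac7{10}c'-\tfrac25\big)<0 .
\]
Consider the deformation to the normal cone of $\pi^{-1}(E)$, with a small parameter $u$, for the class $\alpha+K/k$. By the slope formula of \cite{RT06}, $V\cdot\DF/(2k)$ converges as $k\to\infty$ to
\[
\int_0^u\big(3\chi\cdot(\beta-\tau E)^2-c'(\beta-\tau E)^3\big)\,d\tau .
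\]
The integrand vanishes at $0$ and has negative derivative there. So $\alpha+K/k\notin\cS$ for large $k$.
\end{ex}

\section{Variation in null directions}\label{null}

\subsection{Proof of Theorem \ref{C}}
Put $\gamma=\alpha-\alpha'$. Let $\cA'=p^*\alpha'-D$ be a K\"ahler test configuration for $\alpha'$, with $D$ supported on $G_1\cup\dots\cup G_N$. Set $\alpha_t=\alpha'+t\gamma$ and $\cA_t=p^*\alpha_t-D$ for $t\in[0,1]$. Since $\gamma$ is null, $p^*\gamma$ contributes nothing to intersection numbers on subvarieties of $\cX$ that do not dominate $X$.

We first check that $\cA_1$ is a K\"ahler test configuration. Choose $c>0$ such that $\cA_0+c\cX_0$ is K\"ahler. The function $V(t)^{1/n}=(\alpha_t^n)^{1/n}$ is concave, so $V(t)\ge V(0)$. For an irreducible $Z\subset\cX$, consider the change in $(\cA_t+c\cX_0)^{\dim Z}\cdot Z$ from its value at $t=0$. The terms involving $D$ do not change. There are three cases.
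\begin{itemize}
\item If $\dim Z<n$, the change is zero.
\item If $\dim Z=n$, the push-forward of $Z$ to $X\times\PP^1$ is cohomologous to $d\,[X\times\{0\}]+[B\times\PP^1]$, with $d\ge0$ and $B$ a divisor on $X$. The change is $d\,(V(t)-V(0))\geq 0$.
\item If $Z=\cX$, the change is $(n+1)c\,(V(t)-V(0))\geq 0$.
\end{itemize}
All these intersection numbers therefore stay positive along the path. By the Demailly--P\u aun theorem \cite{DP04}, $\cA_1+c\cX_0$ is K\"ahler.

Every non-zero term in the expansions of $\cA_t^{n+1}$ and $(p^*K+R)\cdot\cA_t^n$ contains a factor $D$ or $R$. Both numbers are thus independent of $t$. Since $\cA_0^{n+1}=-(n+1)V(0)\J(\cA_0)$, we obtain
\[
\DF(\cA_0)=\frac{V(1)}{V(0)}\,\DF(\cA_1)+\big(s(0)-s(1)\big)\J(\cA_0).
\]
As $K$ is the class of a non-zero effective divisor, $K\cdot\alpha_t^{n-1}$ is a positive constant. Hence $V(0)<V(1)$ implies $s(0)>s(1)$. Since $\DF(\cA_1)\ge0$, the class $\alpha'$ is uniformly K-stable, and so cscK. \qed

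\begin{cor}\label{nullae}
If $X$ as in Theorem \ref{C} has a null class $\gamma\ne0$, then $\cN$ has measure zero.
\end{cor}

\begin{proof}
On a line through a K\"ahler class and parallel to $\gamma$, the polynomial $V$ is non-constant by the Hodge index theorem. By Theorem \ref{C}, it takes the same value at all points of $\cN$ on that line. So there are finitely many such points, and Fubini's theorem applies.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
Let $\sigma:X\to M$ be the blow-up, with exceptional divisors $E_i$. A K\"ahler class on $X$ has the form $\alpha=\sigma^*\alpha_0-\sum e_iE_i$ with $e_i>0$. We have $K=(n-1)\sum E_i$, so $s>0$.

Let $\cA=p^*\alpha-D$ be a K\"ahler test configuration, with $D$ supported on $G_1\cup\dots\cup G_N$. Then $V\cdot\DF=K_{\cX/\PP^1}\cdot\cA^n+sV\J$. By Theorem \ref{tru}, it suffices to show that $K_{\cX/\PP^1}\cdot\cA^n\ge0$.

By the hypothesis on the $x_i$, each $p(G_j)$ with $j\ge1$ is either contained in some $E_i$ or disjoint from all of them. Split $D=D'+D''$ and $R=R'+R''$ accordingly. Let $\cX'\to X\times\PP^1$ be the modification that agrees with $\cX$ over a neighbourhood of $\bigcup E_i$ and is an isomorphism away from $\bigcup E_i$. On $\cX'$ put $\mathcal L=-\sum e_ip^*E_i-D'$. The divisor $p^*K+R'$ is supported over the points $x_i$, so
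\[
K_{\cX/\PP^1}\cdot\cA^n=K_{\cX'/\PP^1}\cdot\mathcal L^n+R''\cdot\cA^n\ \ge\ K_{\cX'/\PP^1}\cdot\mathcal L^n .
\]

Choose $c>0$ such that $\cA+c\cX_0$ is K\"ahler. Over a small ball around $x_i$, the class $\mathcal L+c\cX'_0$ agrees with $\cA+c\cX_0$. Over $M\setminus\{x_1,\dots,x_k\}$, it is a positive multiple of the point class of $\PP^1$. It is therefore relatively K\"ahler over $M$. Fix a K\"ahler class $\omega$ on $M$. For $\lambda\gg0$, the class $\lambda p^*\sigma^*\omega+\mathcal L$ is then a K\"ahler test configuration for
\[
\alpha_\lambda=\lambda\sigma^*\omega-\sum e_iE_i .
\]

The class $\omega$ contains a Ricci-flat metric, and $M$ has no non-zero holomorphic vector fields with zeros. By \cite[Theorem 1.1]{AP06}, $\alpha_\lambda$ is cscK for $\lambda\gg0$. By \cite{SD18} it is K-semistable, which gives
\[
K_{\cX'/\PP^1}\cdot\mathcal L^n-s(\alpha_\lambda)\frac{\mathcal L^{n+1}}{n+1}\ \ge\ 0 .
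\]
No terms involving $\omega$ appear, because $\mathcal L$ and $K_{\cX'/\PP^1}$ are represented by divisors supported over the $x_i$. Finally $s(\alpha_\lambda)\to0$ as $\lambda\to\infty$, so $K_{\cX'/\PP^1}\cdot\mathcal L^n\ge0$. \qed

\section{Variation along exceptional curves}\label{exc}

\noindent In Sections \ref{slices}--\ref{descent}, $X$ is a projective surface and $\sigma:X\to M$ is the blow-up of $k\geq1$ distinct points on a smooth surface with $K_M$ nef. Thus $K=K_0+\sum E_i$, where $K_0=\sigma^*K_M$. Classes lie in $N^1(X)_\RR$, and models have reduced central fibre.

No single direction now improves all test configurations. We show instead that one of finitely many directions turns a nearly destabilising test configuration into a destabilising one.

\begin{prop}\label{main}
Let $\alpha$ be an ample class that is not cscK. There is a non-zero class $\gamma\in\{K_0,E_1,\dots,E_k\}$ such that $\alpha-t\gamma\notin\cS$ for all sufficiently small $t>0$.
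\end{prop}

\subsection{Slices of a test configuration}\label{slices}
Let $\cA=p^*\alpha+\sum c_jG_j$ be a big test configuration. For $j\ge1$, the restriction $v_j$ of $\ord_{G_j}$ to $\CC(X)$ has the form $r_j\ord_{F_j}$, where $r_j$ is a positive integer and $F_j$ is a prime divisor over $X$. Moreover $\ord_{G_j}R=r_jA_X(F_j)$, where $A_X$ is the log discrepancy \cite[\S4]{BHJ17}.

Choose a birational morphism $\mu:Y\to X$, with $Y$ smooth, on which all the $F_j$ are curves. For a prime divisor $F\subset Y$ and $\tau\in[0,c_0]$ put
\[
d_F(\tau)=\max\Big(\{0\}\cup\{(\tau-c_j)/r_j:\ j\geq1,\ F_j=F\}\Big).
\]
These functions are convex and non-decreasing, and they vanish near $0$. The \emph{slice} of $\cA$ at $\tau$ is the class $\mu^*\alpha-\sum d_F(\tau)F$. Let $P_\tau$ be the positive part of its Zariski decomposition if the slice is big, and let $P_\tau=0$ otherwise. Let $\Delta_\tau$ be the sum of the curves $F$ with $d_F(\tau)>0$.

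Formulas of the following kind are well known, see \cite{BJ23,MW25}.

\begin{lem}\label{slice}
We have $P_\tau\cdot F=0$ for every $\mu$-exceptional curve $F\not\subset\Delta_\tau$. For $\theta\in N^1(X)_\RR$,
\begin{gather*}
U=\int_0^{c_0}P_\tau^2\,d\tau,\qquad
\langle\cA^2\rangle\cdot p^*\theta=2\int_0^{c_0}\mu^*\theta\cdot P_\tau\,d\tau,\\
\langle\cA^2\rangle\cdot K_{\cX/\PP^1}=2\int_0^{c_0}(K_Y+\Delta_\tau)\cdot P_\tau\,d\tau .
\end{gather*}
\end{lem}

\begin{proof}
The slice has non-positive degree on such a curve $F$. So $P_\tau\cdot F=0$, whether or not $F$ lies in the negative part.

Suppose that $\alpha$ and the $c_j$ are rational, and let $z$ be the coordinate on $\PP^1$. For divisible $m$, the weight spaces of $H^0(\cX,m\cA)$ consist of the sections $\varsigma z^{-\lambda}$ with
\[
\varsigma\in H^0(X,m\alpha),\qquad 0\le\lambda\le mc_0,\qquad v_j(\varsigma)\ge\lambda-mc_j\quad(j\geq1).
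\]
Summing their dimensions and letting $m\to\infty$ gives the formula for $U$. It extends to real data by continuity.

We now differentiate this formula under the integral, using (V1). This is legitimate because the volume is locally Lipschitz and, by convexity of the $d_F$, at most one slice lies on the boundary of the big cone. The direction $p^*\theta$ gives the second formula.

Adding $\varepsilon K_{\cX/\PP^1}$ to $\cA$ replaces $\alpha$ by $\alpha+\varepsilon K$ and $c_j$ by $c_j+\varepsilon r_jA_X(F_j)$ for $j\ge1$. For all but finitely many $\tau$, the slice then moves with velocity $\mu^*K+\sum_{F\subset\Delta_\tau}A_X(F)F$. This class differs from $K_Y+\Delta_\tau$ by exceptional curves not contained in $\Delta_\tau$, which gives the third formula.
\end{proof}

\subsection{Enlarging an exceptional curve}
Fix $E=E_i$, with strict transform $\tE\subset Y$. For $t\geq0$ so small that $\alpha_t=\alpha-tE$ is ample, put $e(t)=\alpha_t\cdot E=e(0)+t$. Consider the big test configurations
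\[
\cA_t=p^*\alpha_t+c_0G_0+\sum_{j\ge1}\big(c_j+tv_j(E)\big)G_j .
\]
Set
\[
\zeta(\tau,t)=\mu^*\alpha-\sum_{F\ne\tE}d_F(\tau)F-\max\{d_{\tE}(\tau),t\}\tE .
\]
If $\zeta$ is big, let $\zeta=P+N$ be its Zariski decomposition. Otherwise put $P=0$. In the first case the divisor
\begin{equation}\label{Z}
Z=\sum_{F\ne\tE}d_FF+\max\{d_{\tE},t\}\tE+N-t\mu^*E
\end{equation}
represents $\mu^*\alpha_t-P$. It is effective by the negativity lemma, since $-Z$ is $\mu$-nef and $\mu_*Z\ge0$.

The slice of $\cA_t$ is $\mu^*\alpha-\sum_F\max\{d_F,t\ord_FE\}F$. It lies between $P$ and $\zeta$, so its positive part is $P$. Let $\Delta^\circ=\Delta^\circ_\tau$ be the sum of the curves $F\ne\tE$ with $d_F(\tau)>0$, and define
\[
(Q,x)=\begin{cases}
\big((K_Y+\Delta^\circ+\tE)\cdot P,\ 0\big)&\text{if } t<d_{\tE}(\tau),\\
\big((K_Y+\Delta^\circ)\cdot P,\ \tE\cdot P\big)&\text{if } t\ge d_{\tE}(\tau).
\end{cases}
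\]
Put $\bar Q(t)=\int_0^{c_0}Q\,d\tau$ and $\xi(t)=\int_0^{c_0}x\,d\tau$. The components of $\Delta^\circ$ with $d_F\le t\ord_FE$ are $\mu$-exceptional, so they have degree zero against $P$. Lemma \ref{slice} therefore gives
\begin{equation}\label{basic}
\Phi=2\bar Q-sU,\qquad U'=-2\xi\ \text{ almost everywhere}.
\end{equation}

If $x>0$, then $\tE$ is not a component of $N$ or of $Z$, and $x=e-Z\cdot\tE$. Thus $0\le x\le e$. Define
\[
q=1\ \text{ if }x=e,\qquad q=\tfrac12\ \text{ if }0<x<e,\qquad q=0\ \text{ if }x=0 .
\]

\begin{lem}\label{concave}
For each $t$ we have $\int_0^{c_0}q\,d\tau\le\xi/e$.
\end{lem}

\begin{proof}
Suppose that $x>0$ at $\tau_1$ and at $\tau_2$. Let $\tau$ be a convex combination of these values, and let $P_*$ be the same combination of the two positive parts. By convexity of the $d_F$, the difference $\zeta(\tau,t)-P_*$ is an effective divisor not containing $\tE$. Since $P_*$ is nef, this divisor dominates $N(\tau,t)$. Hence $P(\tau,t)\cdot\tE\ge P_*\cdot\tE$.

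So $\{x>0\}$ is an interval, on which $x$ is concave. Since $x=e$ near $\tau=0$, the mean value of $x$ on the interval $\{0<x<e\}$ is at least $e/2$.
\end{proof}

The next lemma is where we use that the blown-up points are distinct. The functions $Q$ and $x$ are right continuous in $t$, and we write $d$ for their Stieltjes differentials.

\begin{lem}\label{adj}
For each fixed $\tau$,
\[
dQ\le q\,dt,\qquad dQ+dx\le\big(q+\mathbf 1_{\{P\ne0\}}\big)\,dt .
\]
\end{lem}

\begin{proof}
For $t<d_{\tE}(\tau)$ nothing varies. At $t=d_{\tE}(\tau)$, the function $Q$ decreases by $\tE\cdot P$ and $x$ increases by the same amount. When $\zeta$ ceases to be big, both drop to zero from non-negative values, because $K_Y$ is pseudoeffective.

At the remaining times $P$ is continuous and piecewise affine in $t$ \cite{BKS04}. Consider an open interval on which $P$ is affine and the support $\Sigma$ of $N$ is constant. If $\tE\subset\Sigma$, then $P$ is constant and $x=0$, so there is nothing to prove. Otherwise $P'=-\hE$, where
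\[
\hE=\tE+\sum_{C\subset\Sigma}\lambda_CC,\qquad \hE\cdot C=0\ \text{ for all } C\subset\Sigma .
\]
We have $\lambda_C\ge0$ because $\Sigma$ is negative definite, and $x'=-\hE^2$. Moreover $x>0$ on the interval. Indeed, otherwise the non-negative affine function $x$ would vanish identically, and $P\cdot\hE=\hE^2=0$ would contradict the Hodge index theorem.

Let $\Delta'$ be the sum of the components of $\Delta^\circ$ that are not in $\Sigma$. Then $-Q'=(K_Y+\Delta')\cdot\hE$. We claim that
\begin{align}
(K_Y+\Delta'-\tE)\cdot\hE&\ge0,\label{minus}\\
(K_Y+\Delta'+\tE)\cdot\hE&\ge-2q.\label{plus}
\end{align}
Adding these gives $Q'\le q$. Since $\tE\cdot\hE=-x'$, the inequality \eqref{plus} also gives $Q'+x'\le2q\le q+1$. So the claim implies the lemma.

\emph{Proof of \eqref{minus}.} The divisor $\hE$ is effective and has non-negative degree on every curve other than $\tE$. The coefficient of $E$ in $K-K_0$ is one. Hence $K_Y+\Delta'-\tE$ is the sum of the nef class $\mu^*K_0$ and an effective divisor not containing $\tE$.

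\emph{Proof of \eqref{plus}.} Say that $\tE$ is \emph{joined} to $\Delta'$ if they meet, or are connected by a chain of curves of $\Sigma$. Suppose that they are not joined. Let $Z_1$ be the part of the divisor \eqref{Z} supported on the connected components of $\Sigma$ that meet $\tE$. Since $Z$ is supported on $\Delta'\cup\Sigma$, every curve $C$ of these components satisfies
\[
Z_1\cdot C=Z\cdot C=\mu^*\alpha_t\cdot C\ge0 .
\]
Thus $Z_1^2\ge0$, which forces $Z_1=0$. Then $Z\cdot\tE=0$ and $x=e$. It therefore suffices to show that the left-hand side of \eqref{plus} is always at least $-2$, and is at least $-1$ when $\tE$ is joined to $\Delta'$.

Contracting a $(-1)$-curve of $\Sigma$ does not change this number, because $\hE$ is orthogonal to that curve. It also preserves the property of being joined. So we may assume that $K_Y\cdot C\ge0$ for all $C\subset\Sigma$.

If $\tE$ is joined to $\Delta'$, let $L$ be a shortest connecting chain in $\Sigma$, possibly empty. Otherwise let $L=0$. Put $B=K_Y+\Delta'+\tE+L$. Then $B\cdot C\ge0$ for the curves $C\subset\Sigma$ outside $L$. For the curves of $L$, adjunction gives $B\cdot C\ge-2+2=0$. Consequently
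\[
(K_Y+\Delta'+\tE)\cdot\hE=B\cdot\hE\ \ge\ B\cdot\tE\ \ge\ -2+(\Delta'+L)\cdot\tE ,
\]
which proves both bounds.
\end{proof}

We now integrate over the slices. Put
\[
\Gamma=\frac{eU}{V}-\xi,\qquad I(t)=2V(0)\int_0^t\frac{e^{-1}+s}{V}\,dt' .
\]
The function $I$ depends only on $\alpha$ and $E$, and it is positive for $t>0$.

\begin{lem}\label{Edir}
Suppose that $\cA$ is a K\"ahler class, and let $\J=\J(\cA)$. As long as $I(t)\le2$,
\[
\Phi(t)\le\Phi(0)-I(t)\big(\Gamma(0)-t\J\big).
\]
\end{lem}

\begin{proof}
Set
\[
a(t)=\int_0^t\frac\xi e\,dt'-\bar Q(t)+\bar Q(0),
\]
and let $T(t)$ be the measure of $\{\tau:P(\tau,t)\ne0\}$. By Lemmas \ref{concave} and \ref{adj}, the function $a$ is non-decreasing and $d\xi\le T\,dt+da$.

We have $V'=-2e$ and $(K\cdot\alpha_t)'=1$, so $s'=2(1+se)/V$. Hence \eqref{basic} gives
\begin{equation}\label{Phit}
\Phi(t)=\Phi(0)-2a(t)-2\int_0^t(e^{-1}+s)\,\Gamma\,dt' .
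\end{equation}

To bound $\Gamma$ from below, we compute
\[
d(V\Gamma)=d(eU-V\xi)=U\,dt-V\,d\xi\ \ge\ -(VT-U)\,dt-V\,da .
\]
Here $VT-U$ is the integral of $V-P^2\ge0$ over the set $\{P\ne0\}$. The integrand is non-increasing in $t$, since its derivative is $-2e+2x\le0$. Therefore
\[
VT-U\le c_0V(0)-U(0)=V(0)\J .
\]
Since also $V\le V(0)$, we obtain for $0\le t'\le t$
\[
V(t')\Gamma(t')\ge V(0)\big(\Gamma(0)-t\J-a(t)\big).
\]
Substituting in \eqref{Phit} gives
\[
\Phi(t)\le\Phi(0)-\big(2-I(t)\big)a(t)-I(t)\big(\Gamma(0)-t\J\big).
\]
As $a(t)\ge0$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{main}}\label{descent}
Since $\cS$ is closed, we may assume that $\alpha\in\cS$. Let $\cA$ be a big test configuration for $\alpha$ whose class is K\"ahler. Put $e_i=\alpha\cdot E_i$. Write $\xi_i$ and $\Gamma_i$ for the numbers $\xi(0)$ and $\Gamma(0)$ attached to $E=E_i$.

We first apply Section \ref{nef} with $\theta=K_0$. Along the line $\alpha+tK_0$, the $e_i$ are constant and $sV=V'+2\sum e_i$. Hence
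\begin{equation}\label{split}
\Phi=\frac WV+\langle\cA_t^2\rangle\cdot\Big(R+\sum p^*E_i\Big)-2\Big(\sum e_i\Big)\frac UV .
\end{equation}
The middle term is non-decreasing by (V2), and $W$ is non-decreasing by Lemma \ref{wr}. Since $(U/V)'=W/V^2$, it follows that $d\Phi\ge-(sW/V)\,dt$. Using $s>0$, and $W(t)\le W(0)$ for $t\le0$, we get for small $t>0$
\begin{equation}\label{Kdir}
\Phi(-t)\le\Phi(0)+W(0)\int_{-t}^0\frac sV\,dt' .
\end{equation}

Next, Lemma \ref{slice} gives $\cA^2\cdot p^*E_i\ge2\xi_i$. Evaluating \eqref{split} at $t=0$ and applying Lemma \ref{ent}, we find
\begin{equation}\label{dich}
\Phi(0)\ \ge\ \frac{W(0)}V+\delta V\J-2\sum_{i=1}^k\Gamma_i .
\end{equation}

By Theorem \ref{tru}, $\alpha$ is not uniformly K-stable. So there is a sequence of such test configurations with $\J>0$ and $\Phi(0)/\J\to0$. By \eqref{dich}, after passing to a subsequence there is a fixed $\eta>0$ such that one of the following holds along the whole sequence.
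\begin{enumerate}
\item $W(0)\le-\eta\J$. Then $K_0\ne0$. Fix any $t>0$ with $\alpha-tK_0$ ample. By \eqref{Kdir}, $\Phi(-t)<0$ far enough along the sequence.
\item $\Gamma_i\ge\eta\J$ for a fixed $i$. Fix any $t\in(0,\eta)$ with $\alpha-tE_i$ ample and $I(t)\le2$. By Lemma \ref{Edir}, $\Phi(t)<0$ far enough along the sequence.
\end{enumerate}
In either case, for each small $t>0$ we have found a big test configuration for $\alpha-t\gamma$ with $\Phi<0$, where $\gamma=K_0$ or $\gamma=E_i$ respectively. Theorem \ref{tru} shows that $\alpha-t\gamma\notin\cS$. \qed

\subsection{Proof of Theorem \ref{A}}
If $K=0$, then $\cN$ is empty by Yau's theorem. Otherwise $K$ is the class of a non-zero effective $\mathbb Q$-divisor.

The set $\cN$ is closed, so it is nowhere dense as soon as it has measure zero. Outside $\cN$, a K-semistable class is cscK, hence uniformly K-stable, hence K-stable. It therefore only remains to prove the assertions about measure.

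In case (b) there is a non-zero class orthogonal to all curves, and Corollary \ref{nullae} applies.

If $X$ is minimal, every line parallel to $K$ meets $\cN$ at most once, by Corollary \ref{cone}. Fubini's theorem then applies both in $H^{1,1}(X,\RR)$ and in $N^1(X)_\RR$.

Suppose finally that $X$ is projective, is not minimal, and satisfies (a). For a non-zero $\gamma\in N^1(X)_\RR$, let $\cS_\gamma$ be the set of $\alpha\in\cS\cap N^1(X)_\RR$ such that $\alpha-t\gamma\notin\cS$ for all small $t>0$. It is a Borel set, because $\cS$ is closed. On a line parallel to $\gamma$, its points are right endpoints of disjoint open intervals, so there are at most countably many of them. Thus $\cS_\gamma$ has measure zero in $N^1(X)_\RR$. By Proposition \ref{main}, finitely many such sets cover $\cN\cap N^1(X)_\RR$.

This proves the last assertion of the theorem. It also completes case (a): if (b) fails, then $X$ is projective and $N^1(X)_\RR=H^{1,1}(X,\RR)$. \qed

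\end{document}
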